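\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Tm}{T_{\max}}
\newcommand{\Tc}{T_{\rm cond}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\begin{document}
\title{On the time of blow-up and condensation for the Nordheim equation for bosons.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We consider the isotropic, spatially homogeneous Nordheim equation. If the particle density exceeds its critical value by a small amount $\delta$, we prove that every weak solution contains a Dirac mass at the origin after a time of order $\log(1/\delta)$, and that this order is optimal. For bounded data, we prove that condensation starts exactly at the time of blow-up in $L^\infty$. The logarithmic bound comes from a third result: every weak solution converges to equilibrium exponentially fast in total variation, uniformly across the critical curve.

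\section{Introduction.}

The momentum distribution $F(t,p)$ of a dilute homogeneous gas of bosons is governed by the Nordheim equation
\begin{multline}\label{N3}
\partial_tF_1=\iiint\big[F_3F_4(1+F_1+F_2)-F_1F_2(1+F_3+F_4)\big]\\
\times\delta(p_1+p_2-p_3-p_4)\,\delta(x_1+x_2-x_3-x_4)\,dp_2dp_3dp_4,
\end{multline}
where $p_j\in\mathbb R^3$, $x_j=|p_j|^2/2$ and $F_j=F(t,p_j)$. For isotropic distributions $F(t,p)=f(t,x)$, and in a suitable unit of time, it becomes
\begin{equation}\label{N}
\sqrt{x_1}\,\partial_tf_1=\iint\Phi\,\big[f_3f_4(1+f_1+f_2)-f_1f_2(1+f_3+f_4)\big]dx_3dx_4,
\end{equation}
with $x_1+x_2=x_3+x_4$ and $\Phi=\sqrt{(\min_jx_j)_+}$.

The particles are distributed in energy according to the measure $dg=f\sqrt x\,dx$. Its mass $M=\int dg$ and energy $E=\int x\,dg$ are conserved. (We omit the factor $4\pi\sqrt2$ used in \cite{EV2}.) The equilibrium with given $M,E>0$ is
\begin{equation}\label{eq}
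g_\infty=(M-M_c(E))_+\,\delta_0+\frac{\sqrt x\,dx}{e^{\ell_\infty(x)}-1},\qquad \ell_\infty(x)=\alpha_\infty+\beta_\infty x .
\end{equation}
Here $\alpha_\infty\ge0$ and $\beta_\infty>0$ depend continuously on $(M,E)$, and $\alpha_\infty=0$ exactly when $M$ is at least
\[
M_c(E)=\Gamma(\tfrac32)\zeta(\tfrac32)\left(\frac{E}{\Gamma(\frac52)\zeta(\frac52)}\right)^{3/5}.
\]
Data with $M>M_c(E)$ are called supercritical, and a Dirac mass at $x=0$ is called a condensate.

Lu constructed global weak solutions in \cite{Lu04} and studied their long time behaviour in \cite{Lu05}. Singularity formation for data concentrated near the origin was established by Escobedo and Vel\'azquez \cite{EV1} and by Lu \cite{Lu13,Lu14}. In \cite{EV2}, Escobedo and Vel\'azquez showed that every bounded supercritical solution blows up at a finite time $\Tm$, and that supercritical weak solutions condense at a finite time $\Tc$. Their argument does not estimate these times. The numerical work \cite{LLPR,ST} suggests that $\Tc=\Tm$, and this equality is left open in \cite{EV2}. Lower bounds for the rate of blow-up were obtained in \cite{BV}.

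The strongest quantitative result that we know is due to Cai and Lu \cite{CL19}. For every initial measure they construct a weak solution which tends to $g_\infty$ in total variation, at the rate $t^{-\lambda}$ for any $\lambda<1/152$ in the case of (\ref{N}). Kernels which degenerate at small energies are treated in \cite{CL19,CL26} and by Luo and Liu \cite{LL}, again with algebraic relaxation estimates.

In this paper we prove that $\Tc=\Tm$. We also prove that the largest possible value of this time is comparable to $\log(1/\delta)$ as $\delta=M-M_c(E)$ tends to zero, and that the convergence to equilibrium is exponential. The upper bounds hold for all weak solutions, however they are constructed. We do not remove the assumption of isotropy. As far as we know, finite time blow-up for non-isotropic solutions of (\ref{N3}) remains open; see \cite{BE,LiLu} for the existence theory.

Let us describe the ideas. The first ingredient is a condensation condition: a mass $N$ with energies below $R$ produces a condensate within a time of order $RN^{-2}\log(1/R)$. The proof iterates over dyadic scales and uses the positivity of the cubic terms on convex test functions, following \cite{Lu13,CL19,LL}. The corresponding time in \cite{LL} carries the square of the logarithm. It is essential for us to have only its first power, because we can then combine the condition with an upper bound for the growth of bounded solutions and apply Gronwall's lemma. This gives $\Tc=\Tm$.

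The second ingredient is a linear inequality between the relative entropy and its dissipation. For classical hard spheres such an inequality, conjectured by Cercignani, fails under bounds on polynomial moments; see \cite{BC} and the survey \cite{DMV}. We prove it for isotropic measures with a bounded moment $\int e^{a\sqrt x}dg$, which the equation creates. The main difficulty is the singularity of $g_\infty$ at the origin. We approximate $\log(1+1/f)$ by an affine function on each dyadic interval. We then compare $g$ with the equilibrium whose slope comes from the largest interval and whose intercept comes from the smallest one.

The paper is organized as follows. Section 2 recalls the notions of solution and Section 3 states the results. Section 4 collects some known formulas, and Section 5 controls the large energies. The condensation condition is proved in Section 6 and the equality $\Tc=\Tm$ in Section 7. Section 8 proves the entropy inequality for arbitrary weak solutions, and Section 9 the lower bound for the dissipation. Section 10 concludes the proof of the upper bounds. Section 11 shows that the logarithm is optimal.

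\section{Weak and mild solutions.}

\subsection{Weak solutions.}

For $x_1,x_2,x_3\ge0$ and $x_4=x_1+x_2-x_3$ we write
\[
\Delta\varphi=\varphi(x_3)+\varphi(x_4)-\varphi(x_1)-\varphi(x_2),\qquad w=\frac{\Phi}{\sqrt{x_1x_2x_3}} .
\]
If $x_4>0$ and exactly one of $x_1,x_2,x_3$ vanishes, $w$ and similar quotients are defined by continuity. We put $w=0$ if $x_4\le0$ or if two of them vanish. If $y\le z$ are the two largest of $x_1,x_2,x_3$, then where $w\neq0$
\begin{equation}\label{wb}
w\le(yz)^{-1/2},\qquad|\Delta\varphi|\le yz\sup|\varphi''| .
\end{equation}
To a nonnegative measure $g$ on $[0,\infty)$ we associate $\Pi=\Pi_2+\Pi_3$ and $\cC=\cC_2+\cC_3$, where
\[
d\Pi_2=\tfrac12w\sqrt{x_3}\,dg_1dg_2dx_3,\qquad d\Pi_3=w\,dg_1dg_2dg_3,\qquad \cC_j[\varphi]=\int\Delta\varphi\,d\Pi_j .
\]

\begin{definition}
A weak solution of (\ref{N}) is a weakly continuous family $(g_t)_{t\ge0}$ of nonnegative measures on $[0,\infty)$, with constant mass $M>0$ and constant energy $E>0$, such that
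\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,dg_t=\cC[\varphi]
\end{equation}
for every bounded $\varphi$ with bounded Lipschitz derivative. Its condensation time is $\Tc=\inf\{t:g_t(\{0\})>0\}$.
\end{definition}

These are the conservative solutions of Lu. One exists for every initial measure with finite mass and energy (see \cite{Lu04}, and Definition 1.1 of \cite{CL19} with the remark following it). We do not assume that it is unique. Since the energy is conserved, we may add multiples of $x$ to $\varphi$.

\subsection{Mild solutions.}

\begin{theorem}[\cite{EV1}]\label{mild}
Let $f_0\ge0$ and $\sup(1+x)^\gamma f_0<\infty$ with $\gamma>3$. Then (\ref{N}) has a unique mild solution $f\ge0$ on a maximal interval $[0,\Tm)$, with $\sup_x(1+x)^\gamma f$ locally bounded in time. It is locally Lipschitz in time with values in $L^\infty$, it satisfies (\ref{N}) almost everywhere, it conserves mass and energy, and $f\sqrt x\,dx$ satisfies (\ref{weak}). If $\Tm<\infty$, then $\limsup_{t\to\Tm}\|f(t)\|_{L^\infty}=\infty$.
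\end{theorem}

A \emph{continuation} of $f$ is a weak solution equal to $f\sqrt x\,dx$ for $t<\Tm$. Continuations exist. Indeed, (\ref{weak}) gives a weak limit at $\Tm$. The moment bounds of Section 5, whose proof is local in time, show that no energy is lost in this limit. We can then restart from it.

\section{Statements of the main results.}

Throughout, $\cK$ is a compact subset of $(0,\infty)^2$ containing $(M,E)$. Unless stated otherwise, the positive constants $C,c$ depend only on $\cK$.

\subsection{Blow-up and condensation for supercritical data.}

\begin{theorem}\label{T1}
There is $C=C(\cK)$ with the following property. Suppose that $\delta=M-M_c(E)>0$, and put $T_\delta=C\log(2+1/\delta)$. Then every weak solution with mass $M$ and energy $E$ satisfies
\[
g_t(\{0\})\ge\delta/2\qquad\text{for all }t\ge T_\delta .
\]
Every mild solution with mass $M$ and energy $E$ satisfies $\Tm\le T_\delta$.
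\end{theorem}

\begin{theorem}\label{T2}
Given $E>0$, there is $c>0$ such that for all small $\delta>0$ some mild solution with energy $E$ and mass $M_c(E)+\delta$ satisfies $\Tm\ge c\log(1/\delta)$.
\end{theorem}

\subsection{Blow-up and condensation are simultaneous.}

The next two results hold for subcritical, critical and supercritical data.

\begin{theorem}\label{T3}
Let $f\not\equiv0$ be a mild solution and $g$ any continuation of it. Then $\Tc=\Tm$, and $g_t(\{0\})>0$ for every $t>\Tm$.
\end{theorem}

\subsection{Exponential convergence to equilibrium.}

\begin{theorem}\label{T4}
There are $C,c>0$, depending only on $\cK$, such that every weak solution satisfies
\[
\int_{[0,\infty)}(1+x)\,d|g_t-g_\infty|\le Ce^{-ct},\qquad t\ge0 .
\]
\end{theorem}

The set $\cK$ may intersect the critical curve. On such sets Theorem \ref{T2} shows that no uniform rate can be faster than exponential. Our proof of Theorem \ref{T4} uses compactness and gives no numerical value of $c$.

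\section{Summary of some known formulas.}

For $\{x_1,x_2\}=\{y,z\}$ with $y\le z$, direct integration gives
\begin{equation}\label{V}
V(y,z):=\int_0^{y+z}\Phi\,dx_3=\sqrt y\,(z+y/3),\qquad \sqrt z\le\frac{V(y,z)}{\sqrt{yz}}\le\frac43\sqrt z .
\end{equation}
In particular $\Pi_2$ is a finite measure.

Averaging over the permutations of $x_1,x_2,x_3$, as in \cite{EV1,Lu13}, gives $\cC_3[\varphi]=\iiint\mathcal G_\varphi\,dg\,dg\,dg$ with $\mathcal G_\varphi$ symmetric. For $x\le y\le z$ and $y>0$,
\begin{align}
3\sqrt{yz}\,\mathcal G_\varphi&=\varphi(z+y-x)+\varphi(z-y+x)-2\varphi(z)\nonumber\\
&\quad+\vartheta\,\big[\varphi(z)+\varphi(x+y-z)-\varphi(x)-\varphi(y)\big].\label{G}
\end{align}
Here $\vartheta=\sqrt{(x+y-z)/x}\le1$ if $z<x+y$, and the second line is absent otherwise. If $y=0$, then $\mathcal G_\varphi=0$. Both lines are nonnegative for convex $\varphi$. Moreover,
\begin{equation}\label{Gb}
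|\mathcal G_\varphi|\le C\sup_{[0,y+z]}|\varphi'|,\qquad|\mathcal G_\varphi|\le Cy^{3/2}z^{-1/2}\sup_{[0,y+z]}|\varphi''| .
\end{equation}

For mild solutions we write (\ref{N}) as
\begin{equation}\label{gl}
\partial_tf=\Gamma_2(f,f)+\Gamma_3(f,f,f)-\big(\nu_2(f)+\nu_3(f,f)\big)f .
\end{equation}
With $x=x_1$, the quantities $\sqrt x\,\Gamma_2(a,b)$, $\sqrt x\,\Gamma_3(a,b,c)$ and $\sqrt x\,\nu_2(a)$ are the integrals of $\Phi a_3b_4$, $\Phi a_2b_3c_4$ and $\Phi a_2$ in $dx_3dx_4$. The remaining terms $f_2(f_3+f_4)-f_3f_4$ give
\[
\sqrt x\,\nu_3(a,b)=\iint W(x;y,z)\,a(y)b(z)\,dydz .
\]
The kernel $W$ is symmetric in $y,z$, and for $y\le z$
\[
W=\sqrt{\min\{x,y\}}+\sqrt{\min\{x,y,x+y-z\}_+}-\sqrt{\min\{x,y,y+z-x\}_+}.
\]
Hence
\begin{equation}\label{W}
0\le W\le2\sqrt{\min\{x,y\}}\;\mathbf 1_{\{z\le x+y\}},\qquad y\le z .
\end{equation}
In particular $\nu_3(f,f)\ge0$, a fact used in \cite{Lu14,BV}.

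\section{Estimates for large energies.}

Let $M_s(t)=\int x^sdg_t$. The creation of polynomial moments is classical for hard spheres \cite{MW}, and it is known for (\ref{N}) from Lu's work. We include a proof because we need uniform constants. The use of partial sums of the exponential series is taken from \cite{ACGM}.

\begin{proposition}\label{mom}
Every weak solution satisfies the following estimates.
\begin{itemize}
\item[(i)] $M_s(t)\le C(s,t_0,\cK)$ for $s\ge1$ and $t\ge t_0>0$.
\item[(ii)] $M_{3/2}(t)\le C(1+M_{3/2}(0))$ for $t\ge0$.
\item[(iii)] There are $a_0,A_0>0$, depending only on $\cK$, such that $\int e^{a_0\sqrt x}dg_t\le A_0$ for $t\ge2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $L\ge L_0=\max\{2,2E/M\}$, so that $g_t([0,L])\ge M/2$. Let $\psi_L$ be the $C^1$ function which vanishes on $[0,L]$, has $\psi_L''=1/L$ on $[L,2L]$, and equals $x-3L/2$ for $x\ge2L$.

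If $\{x_1,x_2\}=\{y,z\}$ with $y\le z$, convexity gives $\Delta\psi_L\le y\mathbf 1_{\{z\ge L/2\}}$. If in addition $y\le L$, $z\ge8L$ and $z/4\le x_3\le3z/4$, then $\Phi=\sqrt y$ and $\Delta\psi_L=y-3L/2\le-L/2$. Using (\ref{V}) and the first bound in (\ref{Gb}), we find
\begin{equation}\label{tail}
\frac d{dt}\int\psi_L\,dg_t+cL\int_{z\ge8L}\sqrt z\,dg_t\le C\int_{z\ge L/2}\sqrt z\,dg_t .
\end{equation}
Let $s\ge1$ and $t_1<t_2\le t_3$. Multiply (\ref{tail}) by $L^{s-5/4}\min\{1,(t-t_1)/(t_2-t_1)\}$, integrate from $t_1$, and sum over $L=2^jL_0$, $j\ge0$. Since $\sum_{L\le2z}L^{s-5/4}\le Cz^{s-1}$, we obtain
\[
\sup_{[t_2,t_3]}M_{s-1/4}+\int_{t_2}^{t_3}M_{s+1/4}\,dt\le C\Big(1+\int_{t_1}^{t_3}M_s\,dt\Big),
\]
where $C$ depends also on $s$, $t_2-t_1$ and $t_3-t_1$. Finitely many iterations inside $[t-t_0,t]$, starting from $M_1=E$, prove (i). Summing (\ref{tail}) with the weights $L^{1/2}$ proves (ii) for $t\le1$, and (i) covers $t\ge1$.

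By (i) and truncation, test functions of polynomial growth are admissible for $t>0$. Fix $t_*\ge1$ and $k=72$. For $t_*\le t\le t_*+1$ put
\[
a=(t-t_*)\min\{1,M/2\},\qquad e(x)=\sum_{j=0}^n\frac{(a\sqrt{1+x})^j}{j!},\qquad\omega=(1+x)^ke,
\]
and let $\cE=\int\omega\,dg_t$ and $\cE_0=\int e\,dg_t\le M+a\cE$. Uniformly in $n$,
\[
\omega(y+z)\le\Big(1+\frac y{1+z}\Big)^k\omega(z)e(y),\qquad 0\le\omega''\le\frac{C\omega}{1+x},\qquad\int_0^x\omega\le\frac{1+x}k\,\omega(x).
\]
Thus (\ref{Gb}) gives $\cC_3[\omega]\le C\cE^2$.

The gain part of $\cC_2[\omega]$ is at most $2\iint_{y\le z}z^{-1/2}(\int_0^{y+z}\omega)\,dg\,dg$. If $z\ge1$ and $y\le z/k$, this integrand is at most $(9/k)\sqrt z\,\omega(z)e(y)$. For all other pairs it is at most $C\omega(y)\omega(z)$. By (\ref{V}), the loss part is at least $M\int\sqrt x\,\omega\,dg$. Finally $\partial_t\omega\le a'(1+\sqrt x)\omega$. Therefore
\[
\cE'\le\Big(\frac M2+\frac{\cE_0}4-M\Big)\int\sqrt x\,\omega\,dg_t+\cE+C\cE^2 .
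\]
The first term is nonpositive as long as $a\cE\le M$, and $\cE(t_*)\le C$ by (i). So $\cE\le C$ on an interval $[t_*,t_*+\tau]$, where $\tau\in(0,1]$ depends only on $\cK$. Letting $n\to\infty$ at the time $t_*+\tau$ proves (iii).
\end{proof}

\section{A condensation condition.}

For $0<r\le1$ let $\varphi_r(x)=(1-x/r)_+^2$ and $n_r(t)=\int\varphi_r\,dg_t$. Fix $\Lambda=\Lambda(\cK)\ge\frac43(M+\sqrt{ME})$.

\begin{lemma}\label{one}
For $0<r\le R\le1$, every weak solution satisfies
\[
n_r'+\Lambda n_r\ge\frac{r}{64R^2}\,g_t([r,R])^2\,\big(n_r+r^{3/2}\big).
\]
In particular $e^{\Lambda t}n_r(t)$ and $e^{\Lambda t}g_t(\{0\})$ are nondecreasing.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_r$ and $\mu=g_t([r,R])$. By (\ref{V}), the loss part of $\cC_2[\varphi]$ is at most $\Lambda n_r$. In the gain part we keep only $x_1,x_2\in[r,R]$. This gives at least $R^{-1}\mu^2\int_0^r\sqrt x\,\varphi\,dx=\frac{16}{105}R^{-1}\mu^2r^{3/2}$.

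Since $\mathcal G_\varphi\ge0$, in $\cC_3[\varphi]$ we may keep only the triples $x<r\le y\le z\le R$ with $h=z-y\le r/4$. For them, (\ref{G}) gives
\[
3R\,\mathcal G_\varphi\ge\varphi(x+h)+\vartheta\,[\varphi(x-h)-\varphi(x)].
\]
If $x\le r/2$, the first term is at least $1/16$ and the second is nonnegative. If $x>r/2$, then $\vartheta\ge1/\sqrt2$, and convexity gives $\varphi(x-h)-\varphi(x)\ge\varphi(x)-\varphi(x+h)$. The right-hand side is then at least $\vartheta\varphi(x)$. In both cases $3R\,\mathcal G_\varphi\ge\varphi(x)/16$.

Divide $[r,R]$ into at most $4R/r$ intervals of length at most $r/4$. By the Cauchy--Schwarz inequality, the pairs in $[r,R]^2$ with $|y-z|\le r/4$ have $g\otimes g$ measure at least $\mu^2r/(4R)$. The variable below $r$ can occupy three positions, and the inequality follows. The assertion on $g_t(\{0\})$ follows by letting $r\to0$.
\end{proof}

\begin{proposition}\label{crit}
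There is an absolute constant $C_0$ with the following property. Let $0<R\le1$, $0<\theta\le1/2$ and $n_R(t_0)\ge N>0$. Suppose that
\[
\tau:=\frac{C_0R}{\theta^3N^2}\log\Big(2+\frac N{(\theta R)^{3/2}}\Big)\le\frac1{2\Lambda}.
\]
Then $g_t(\{0\})\ge(1-\theta)Ne^{-\Lambda(t-t_0)}$ for all $t\ge t_0+\tau$.
\end{proposition}

\begin{proof}
A tilde denotes multiplication by $e^{\Lambda(t-t_0)}$. On $[t_0,t_0+\tau]$ we have $g\ge\tilde g/2$. Put
\[
R_j=2^{-j}R,\qquad\varepsilon_j=\frac{\theta N}8\,2^{-j/4},\qquad N_j=N-\sum_{i<j}\varepsilon_i\ge(1-\theta)N,\qquad r_j=\frac{\varepsilon_jR_j}{16N}.
\]
Suppose that $\tilde n_{R_j}\ge N_j$ and $\tilde n_{R_{j+1}}<N_{j+1}$ on a subinterval of $[t_0,t_0+\tau]$ of length $s$. There we have $\tilde g([0,r_j])\le4N$ and
\[
\int(\varphi_{R_j}-\varphi_{R_{j+1}})\,d\tilde g\ge\varepsilon_j .
\]
The integrand is at most $\min\{1,2x/R_j\}$, so $[0,r_j]$ contributes at most $\varepsilon_j/2$. Hence $g([r_j,R_j])\ge\varepsilon_j/4$. Lemma \ref{one} now gives
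\[
\tilde n_{r_j}'\ge\lambda_j\big(\tilde n_{r_j}+r_j^{3/2}\big),\qquad\lambda_j=\frac{r_j\varepsilon_j^2}{2^{10}R_j^2}=\frac{\theta^3N^2}{2^{23}R}\,2^{j/4}.
\]
Since $\tilde n_{r_j}\le\tilde n_{R_{j+1}}<N$, we must have $s\le\lambda_j^{-1}\log(1+Nr_j^{-3/2})$.

If $C_0$ is large, the sum of these bounds over $j\ge0$ is less than $\tau$. Each $\tilde n_{R_j}$ is nondecreasing, so by induction $\tilde n_{R_j}(t_0+\tau)\ge N_j$ for all $j$. We conclude by letting $j\to\infty$ and using Lemma \ref{one}.
\end{proof}

\section{Proof of Theorem \ref{T3}.}

For a mild solution $f$ define
\[
\cT(t)=\sup_{R>0}\frac{g_t([0,R])}{\sqrt R},\qquad I(t)=\int_0^t\cT(s)^2ds,\qquad B(t)=1+\sup_x\sqrt x\,f(t,x).
\]
In this section the constants may depend on $f_0$ and $\Tm$.

\begin{lemma}\label{cont}
If $\Tm<\infty$, then $\log B(t)\le C(1+I(t))$ for $t<\Tm$, and $I(\Tm)=\infty$.
\end{lemma}

\begin{proof}
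In the integral defining $\Gamma_3$, let $y\le z$ be the two smallest of $x_2,x_3,x_4$, and use them as integration variables. The largest is at least $\max\{x/2,z\}$, because $x\le x_3+x_4$. Also $\int_Y^{2Y}f\le\sqrt2\,\cT$ for every $Y>0$. Summing over $Y,Z\in2^{\mathbb Z}x$, we get
\[
\sqrt x\,\Gamma_3(f,f,f)\le CB\,\cT^2\sum_{Y\le Z}\frac{\sqrt{\min\{x,Y\}}}{\sqrt{\max\{x,Z\}}}\le CB\,\cT^2 .
\]
Moreover $\sqrt x\,\Gamma_2(f,f)\le M\int f\le M(2B+M)$. The loss term in (\ref{gl}) is nonnegative, so Gronwall's lemma gives the bound for $\log B$.

If $I(\Tm)<\infty$, then $B$ and $\int f$ stay bounded. Since $\Phi\le\sqrt{x_1}$, we have $\partial_tf\le(1+\|f\|_{L^\infty})(\int f)^2$. Then $f$ stays bounded, contrary to Theorem \ref{mild}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
There is no condensate before $\Tm$, so we may assume $\Tm<\infty$. By Lemma \ref{one} it suffices to exclude that $g_{\Tm+\sigma}(\{0\})=0$ for some $0<\sigma<1/(2\Lambda)$.

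Let $t<\Tm$ be a time at which $\cT\ge4M+2$. Choose $R$ with $g_t([0,R])\ge\cT\sqrt R/2$. Since $g_t([0,R])\le\min\{M,BR\}$, we have $B^{-2}\le R\le1/4$. Moreover $\cT\sqrt R/8\le n_{2R}(t)\le M$.

Consider Proposition \ref{crit} with radius $2R$, $N=n_{2R}(t)$ and $\theta=1/2$. Its time $\tau$ must exceed $\sigma$, since otherwise there would be a condensate at $\Tm+\sigma$. Thus
\[
\sigma<C\,\cT^{-2}(1+\log B)\le C\,\cT^{-2}(1+I).
\]
It follows that $I'=\cT^2\le C\sigma^{-1}(1+I)$ on all of $[0,\Tm)$. Hence $I(\Tm)<\infty$, which contradicts Lemma \ref{cont}.
\end{proof}

\section{Dissipation of entropy for weak solutions.}

Write $g=f\sqrt x\,dx+g^s$ with $g^s$ singular. As in \cite{Lu05,CL19}, the entropy is that of the regular part:
\[
S(g)=\int s(f)\sqrt x\,dx,\qquad s(f)=(1+f)\log(1+f)-f\log f .
\]
Let $\cS$ consist of $0$, the points which are not Lebesgue points of $f$, and the points where $g^s$ does not have density zero. This is a Lebesgue null set which carries $g^s$. Define
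\[
Q=\frac f{1+f}\ \text{ off }\cS,\qquad Q=1\ \text{ on }\cS,\qquad u=-\log Q,\qquad dm=\sqrt x\,dx+dg .
\]
Then $u=s'(f)$ off $\cS$, and
\begin{equation}\label{Qm}
dg=Q\,dm,\qquad\sqrt x\,dx=(1-Q)\,dm,\qquad u\,dg\le\min\{1,\sqrt f\}\sqrt x\,dx .
\end{equation}

Let $Z$ be the set of nonnegative quadruples with $x_1+x_2=x_3+x_4$ and at most one zero entry. The exchanges $x_1\leftrightarrow x_2$ and $(x_1,x_2)\leftrightarrow(x_3,x_4)$ generate a group of eight symmetries of $Z$. We denote the average over this group by $\sharp$.

Let $d\mu_4=w\,dm_1dm_2dm_3$, and define $\mu_j$ in the same way from the three variables other than $x_j$. By (\ref{Qm}), $(1-Q_i)\mu_j=(1-Q_j)\mu_i$: both sides give the same measure, in which one of $x_i,x_j$ is a Lebesgue variable. Hence there is a symmetric measure $\Theta$ on $Z$, vanishing on $\cS^4$, with $\mu_j=(1-Q_j)\Theta$ outside $\cS^4$. Explicitly,
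\begin{align}
d\Theta&=\frac\Phi{\sqrt{x_1x_2}}(1+f_3)(1+f_4)\,dm_1dm_2dx_3&&\text{if }x_3,x_4\notin\cS,\label{Th2}\\
d\Theta&=\frac\Phi{\sqrt{x_1}}(1+f_2)(1+f_3)(1+f_4)\,dm_1dx_3dx_4&&\text{if }x_2,x_3,x_4\notin\cS.\label{Th1}
\end{align}
Let $\Psi(a,b)=(a-b)\log(a/b)\in[0,\infty]$, with $\Psi(0,0)=0$. The dissipation is
\[
D(g)=\frac14\int_Z\Psi(Q_1Q_2,Q_3Q_4)\,d\Theta .
\]

\begin{proposition}\label{Hthm}
Every weak solution satisfies
\[
S(g_{t_2})-S(g_{t_1})\ge\int_{t_1}^{t_2}D(g_t)\,dt,\qquad0<t_1<t_2 .
\]
\end{proposition}

\begin{proof}
Outside $\cS^4$ we have $\Pi_j=p_j\Theta$, with
\[
p_2=\tfrac12Q_1Q_2(1-Q_3)(1-Q_4),\qquad p_3=Q_1Q_2Q_3(1-Q_4).
\]
For bounded $\psi$, a direct calculation gives
\begin{equation}\label{sym}
\big((p_2+p_3)\Delta\psi\big)^\sharp=\tfrac14(Q_1Q_2-Q_3Q_4)\Delta\psi .
\end{equation}

\emph{Step 1: a truncated entropy.} Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,a]$ and to $1$ on $[2a,\infty)$. Let $s_K(0)=0$ and $s_K'=\min\{s',K\}$. Let $\rho_\eta$ be an even mollifier, positive exactly on $(-\eta,\eta)$, with $\eta<a/4$. Put
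\[
f^\eta=\frac{\rho_\eta*g}{\sqrt x},\qquad\psi_\eta=\rho_\eta*\big(\chi s_K'(f^\eta)\big),\qquad\psi=\chi\min\{u,K\}.
\]
By (\ref{weak}) and Fubini's theorem, which (\ref{wb}) justifies,
\[
\frac d{dt}\int\chi s_K(f^\eta)\sqrt x\,dx=\int\Delta\psi_\eta\,d\Pi .
\]
For $\kappa<a/8$, let $Z_\kappa$ be the part of $Z$ where at most one energy is $\le\kappa$. We claim that the contribution of $Z\setminus Z_\kappa$ is at least $-o(1)$ as $\kappa\to0$, uniformly in $\eta$ and boundedly in $t$.

If $\Delta\psi_\eta\ne0$ at a point outside $Z_\kappa$, then one of $x_1,x_2$ and one of $x_3,x_4$ are $\le\kappa$, and the other two exceed $a/2$. This set has $\Pi_2$ measure $O(\kappa)$. For $\Pi_3$ we may assume by symmetry that $x_2\le\kappa$. If $x_4\le\kappa$, the contribution is bounded in absolute value by
\[
C(a,K)\,(g\otimes g)\{0<|x_1-x_3|\le\kappa\},
\]
which tends to zero.

If $x_3\le\kappa$, let $h=x_2-x_3$. We must integrate $\max\{x_2,x_3\}^{-1/2}dg_2dg_3$ against
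\[
\int\big[\psi_\eta(x+h)-\psi_\eta(x)\big]\frac{dg(x)}{\sqrt x}=\int\big[F^\eta(x-h)-F^\eta(x)\big]\chi s_K'(f^\eta)\,dx,
\]
where $F^\eta=\rho_\eta*(x^{-1/2}\mathbf 1_{\{x\ge a/2\}}g)$. For $x\ge7a/8$,
\[
F^\eta(x)-f^\eta(x)=\int\rho_\eta(x-y)\big(y^{-1/2}-x^{-1/2}\big)dg(y).
\]
The derivative of this function is bounded in $L^1(7a/8,\infty)$ uniformly in $\eta$, as in Friedrichs' commutator lemma. We may therefore replace $F^\eta$ by $f^\eta$ with an error $C(a,K)|h|$. By concavity,
\[
\int\big[f^\eta(x-h)-f^\eta(x)\big]\chi s_K'(f^\eta)\,dx\ge\int\big[\chi(x+h)-\chi(x)\big]s_K(f^\eta)\,dx\ge-C(a,K)|h| .
\]
Since $|h|\le\max\{x_2,x_3\}\le\kappa$, the contribution is at least $-C(a,K)\sqrt\kappa$. This proves the claim.

Now let $\eta\to0$. For $|\xi|<1$, $f^\eta(x+\eta\xi)$ tends to $f(x)$ if $x\notin\cS$, and to $\infty$ for $g^s$-almost every $x>0$. Thus $\psi_\eta\to\psi$ $g$-almost everywhere. Also $\liminf\psi_\eta\ge\psi$ everywhere, because $\psi=0$ on $\cS$. Moreover $0\le\psi_\eta\le K$, and $\Pi(Z_\kappa)$ is bounded in time.

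We apply dominated convergence to the terms at $x_1,x_2$, and Fatou's lemma to the terms at $x_3,x_4$. The truncated entropies converge because $s_K$ is sublinear and $s_K(f)\le Kf$. With (\ref{sym}) we get
\begin{equation}\label{step1}
\Big[\int\chi s_K(f)\sqrt x\,dx\Big]_{t_1}^{t_2}\ge\frac14\int_{t_1}^{t_2}\!\!\int_{Z_\kappa}(Q_1Q_2-Q_3Q_4)\Delta\psi\,d\Theta\,dt-o(1)
\end{equation}
as $\kappa\to0$.

\emph{Step 2: removal of the truncations.} Let $\Omega=\{\max\{x_2,x_3\}<\min\{x_1,x_4\}\}$, and let $\Omega'$ be its image under $x_1\leftrightarrow x_2$. These sets are disjoint. With the convention $Qu=0$ if $Q=0$,
\begin{gather*}
(p_2+p_3)\Delta\psi\ge p_3(\psi_4-\psi_1)\mathbf 1_\Omega+p_3(\psi_4-\psi_2)\mathbf 1_{\Omega'}-\mathfrak a,\\
\mathfrak a=p_2(u_1+u_2)+p_3\big(u_1\mathbf 1_{Z\setminus\Omega}+u_2\mathbf 1_{Z\setminus\Omega'}\big).
\end{gather*}
Outside $\Omega$ we have $x_1\le2\max\{x_2,x_3\}$. So (\ref{V}) and (\ref{Qm}) give
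\[
\int\mathfrak a\,d\Theta\le C\int\sqrt f\,(\sqrt x+x)\,dx+C\iint\sqrt{\max\{x_2,x_3\}}\,dg_2dg_3 .
\]
This is bounded for $t\ge t_1$, by the Cauchy--Schwarz inequality and Proposition \ref{mom}(i).

The symmetry $(x_1,x_2)\leftrightarrow(x_4,x_3)$ preserves $\Omega$. The sum of $p_3(\psi_4-\psi_1)$ and its image is $Q_2Q_3(Q_1-Q_4)(\psi_4-\psi_1)$. If $Q_1\ge Q_4$, then $u_4\ge u_1$ and $Q_1-Q_4\le Q_1(1-Q_4)$. On $\Omega$ the sum is then at least $-\mathfrak b$, where
\[
\mathfrak b=p_3u_1|\chi_1-\chi_4|\mathbf 1_\Omega .
\]
The case $Q_4\ge Q_1$ is symmetric. Where $\mathfrak b\ne0$ we have $x_2,x_3<2a$. Since $\int|\chi(x+h)-\chi(x)|dx=|h|$, (\ref{Qm}) gives $\int\mathfrak b\,d\Theta\le M^2\sqrt{2a}$.

By (\ref{sym}), we have shown that
\[
\tfrac14(Q_1Q_2-Q_3Q_4)\Delta\psi+\mathfrak a^\sharp+2\mathfrak b^\sharp\ge0 .
\]
We can therefore let $\kappa\to0$ in (\ref{step1}) by monotone convergence. Finally let $K\to\infty$ and $a\to0$. The function $(Q_1Q_2-Q_3Q_4)\Delta\psi$ tends pointwise to $\Psi(Q_1Q_2,Q_3Q_4)$, and Fatou's lemma concludes the proof.
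\end{proof}

\section{A linear lower bound for the dissipation.}

Let $\ell(x)=\alpha+\beta x$ with $\alpha\ge0$ and $\beta>0$. Put
\[
k(Q,q)=Q\log\frac Qq+(1-Q)\log\frac{1-Q}{1-q},\qquad P(\ell)=-\log(1-e^{-\ell}).
\]
By (\ref{Qm}), the relative entropy can be written as
\begin{equation}\label{rel}
H(g|\ell):=\int k(Q,e^{-\ell})\,dm=\int\ell\,dg+\int\big(P(\ell)-s(f)\big)\sqrt x\,dx\ge0,
\end{equation}
and the same identity holds on any Borel set. Define $H(g)=S(g_\infty)-S(g)$. Then $H(g|\ell)=H(g)+H(g_\infty|\ell)$ and $H(g_\infty|\ell_\infty)=0$. Hence
\begin{equation}\label{dual}
H(g)=H(g|\ell_\infty)\le H(g|\ell)\qquad\text{for all such }\ell .
\end{equation}
Taking $\ell(x)=x$ shows that $H(g)\le C$.

\begin{proposition}\label{EEP}
Given $\cK$, $a_0$ and $A_0$, there is $c>0$ such that $D(g)\ge cH(g)$ for every nonnegative measure $g$ with $(M,E)\in\cK$ and $\int e^{a_0\sqrt x}dg\le A_0$.
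\end{proposition}

We need three lemmas. In them $L\ge1$ is fixed, $0<R\le L$, and the constants depend only on $L$.

\subsection{The energy near the origin.}

\begin{lemma}\label{core}
We have
\begin{gather}
D(g)\ge\frac1{100}\iiint\mathbf 1_{\{u_3\ge\frac54(u_1+u_2)\}}\frac\Phi{\sqrt{x_1x_2}}\,dg_1dg_2dx_3,\label{two}\\
\int_{[0,R)}x\,dg\le C\big(D(g)+R^{3/2}+R\,g([R,2R])\big).\label{en}
\end{gather}
\end{lemma}

\begin{proof}
Let $\sigma=u_3+u_4$, which we may assume finite. On the set in (\ref{two}) we have $\Delta u\ge\sigma/5$. Hence
\[
\Psi(Q_1Q_2,Q_3Q_4)=Q_1Q_2(1-e^{-\Delta u})\Delta u\ge\tfrac1{25}Q_1Q_2\,\sigma(1-e^{-\sigma}).
\]
Since $1+f=(1-e^{-u})^{-1}$, we also have $(1+f_3)(1+f_4)\ge[\sigma(1-e^{-\sigma})]^{-1}$. Now (\ref{two}) follows from (\ref{Th2}).

Let $r_i=(5/4)^iR$, $U_i=[r_i,r_{i+1})$ and $F_i=|U_i|^{-1}\int_{U_i}x^{-1/2}dg$. Let $D_i$ be the part of the integral in (\ref{two}) with $x_1,x_2\in U_i$ and $x_3\in U_{i+2}$. There $\Phi\ge c\sqrt{r_i}$, because $(5/4)^3<2$. The indicator function is at least $1-\frac54(u_1+u_2)(1+f_3)$, because $1+f_3\ge1/u_3$. So (\ref{Qm}) gives
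\[
D_i\ge c\,r_i^{7/2}F_i\big(F_i-\tfrac52(1+F_{i+2})\big).
\]
Thus either $F_i\le3(1+F_{i+2})$ or $r_i^{7/2}F_i^2\le CD_i$. In both cases the numbers $E_i=r_i^{5/2}F_i$ satisfy, for $i<0$,
\[
E_i\le3(4/5)^5E_{i+2}+C\big(r_i^{3/2}+D_i\big).
\]
They are comparable to $\int_{U_i}x\,dg$, and $3(4/5)^5<1$. Summing over $i<0$ proves (\ref{en}).
\end{proof}

\subsection{Affine approximation at one scale.}

Let $I_R=[R,8R]$. Let $D_R$ be the part of $D(g)$ with $x_1\le8R$ and $x_2,x_3,x_4\in I_R$. For an affine function $\ell$ put
\[
e_R(\ell)^2=R^{-3}\int_{I_R}\min\{|u-\ell|,R\}^2dx .
\]
We say that $\ell=a+bx$ is \emph{$R$-admissible} if $|a|\le R/4$ and $|b-1|\le1/4$. Then $0<\ell\le11R$ on $I_R$ and $|\ell|\le2R$ on $[0,R]$.

We use two consequences of $1+f\ge\max\{1,1/u\}$. First, where $x_2,x_3,x_4\notin\cS$ and $u_2,u_3,u_4\le12R$, (\ref{Th1}) gives
\begin{equation}\label{basic}
\Psi(Q_1Q_2,Q_3Q_4)\,d\Theta\ge\frac c{R^3}\,\frac\Phi{\sqrt{x_1}}\min\{|\Delta u|,1\}^2dm_1dx_3dx_4 .
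\end{equation}
Second,
\begin{equation}\label{elem}
(1+f)\min\{|\xi|,1\}^2\ge\frac cR\min\{|\xi|,R\}^2\qquad\text{if }u\le|\xi|+24R .
\end{equation}

\begin{lemma}\label{fit}
There is $\varepsilon_0>0$ such that, if $\ell$ is $R$-admissible and $e_R(\ell)\le\varepsilon_0$, then some affine function $\ell'$ satisfies
\[
e_R(\ell')^2\le CR^{-3/2}D_R,\qquad\sup_{I_R}|\ell'-\ell|\le CR\,e_R(\ell).
\]
\end{lemma}

\begin{proof}
For $v\in L^2(I_R)$, let $\bar v$ be its orthogonal projection on the affine functions. We first note that
\begin{equation}\label{poin}
\int_{I_R}|v-\bar v|^2dx\le CR^{-2}\int_{Z\cap I_R^4}|\Delta v|^2dx_1dx_3dx_4 .
\end{equation}
By scaling we may take $R=1$. For fixed $x_1$, the domain of $(x_3,x_4)$ has area bounded below. Integrating $\Delta v$ over it gives $\|v\|_{L^2}\le C\|\Delta v\|_{L^2}+\|\mathcal Av\|_{L^2}$, where $\mathcal A$ has a bounded kernel and is therefore compact. If $\Delta v=0$, applying $\partial_{x_1}\partial_{x_2}$ with $x_3$ fixed gives $v''=0$ in distributions. So (\ref{poin}) follows by the usual compactness argument.

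Let $v$ be the truncation of $u-\ell$ to $[-R,R]$. Put $\ell'=\ell+\bar v$ and $e^2=R^{-3}\int_{I_R}|v-\bar v|^2\le\varepsilon_0^2$. For small $\varepsilon_0$ we have $\sup_{I_R}|\bar v|\le CR\,e_R(\ell)\le R/8$, and hence $e_R(\ell')\le Ce$.

Call $x\in I_R$ bad if $|u-\ell|>R/4$. At such a point $|v-\bar v|\ge R/8$, so the bad set has measure at most $64e^2R$. The quadruples with two or more bad points therefore contribute at most $CR^5e^4$ to $\int|\Delta v|^2$.

For the other quadruples we may assume, by symmetry, that $x_2,x_3,x_4$ are not bad. Then either $\Delta v=\Delta u$ or $|\Delta u|\ge R/4$. In both cases $|\Delta v|\le16\min\{|\Delta u|,R\}$. Also $u_1\le|\Delta u|+24R$. By (\ref{basic}) and (\ref{elem}), these quadruples contribute at most $CR^{7/2}D_R$.

Thus (\ref{poin}) gives $e^2\le CR^{-3/2}D_R+Ce^4$. The last term is absorbed if $\varepsilon_0$ is small.
\end{proof}

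\begin{lemma}\label{ext}
Let $\ell$ be $R$-admissible with $e_R(\ell)\le\varepsilon_0$, where $\varepsilon_0$ is small enough. Let $X$ be the set of $x\in[0,R]$ at which $\max\{u,|u-\ell|\}\ge R/64$. Then
\begin{equation}\label{cH}
\cH_R(\ell):=\frac1R\int_X\min\{|u-\ell|,1\}^2dm\le C\big(D_R+R^{3/2}e_R(\ell)^2\big).
\end{equation}
If $|\ell|\ge R/32$ on a Borel set $Y\subset[0,R]$, then $Y\subset X$ and
\begin{equation}\label{cons}
R^{-2}\!\int_Y\min\{|u-\ell|,R\}^2\sqrt x\,dx\le C\cH_R(\ell),\qquad R\,m(Y)\le C\big(R^{3/2}+\cH_R(\ell)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $x_1\in[0,R]$ and $x_3,x_4\in[2R,3R]$. Then $x_2\in[3R,6R]$ and $\Phi=\sqrt{x_1}$. We keep the pairs $(x_3,x_4)$ for which $x_2,x_3,x_4$ lie outside $\cS$ and satisfy $|u-\ell|\le R/384$. For every $x_1$ these pairs have measure at least $R^2/2$, if $\varepsilon_0$ is small. On them
\[
\Delta u=\ell(x_1)-u(x_1)+\xi,\qquad|\xi|\le\frac R{128},\qquad\iint\xi^2dx_3dx_4\le CR^4e_R(\ell)^2 .
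\]
By (\ref{basic}), $R^{-3}\iiint\min\{|\Delta u|,1\}^2dm_1dx_3dx_4\le CD_R$.

If $|u-\ell|\ge R/64$ at $x_1$, then $|\Delta u|\ge|u-\ell|/2$. On the rest of $X$ we have $u\ge R/64$, so $dm\le CR^{-1/2}dx$. There we use
\[
\min\{|u-\ell|,1\}^2\le2\min\{|\Delta u|,1\}^2+2\xi^2 .
\]
This proves (\ref{cH}).

The first bound in (\ref{cons}) follows from (\ref{elem}). For the second, the part of $Y$ where $u\ge R/64$ has $m$-measure at most $C\sqrt R$. On the remaining part $|u-\ell|\ge R/64$.
\end{proof}

\subsection{Proof of Proposition \ref{EEP}.}

\begin{proof}
Suppose that the result fails. Then there are measures $g_n$ satisfying the hypotheses, and numbers $d_n>0$, with $D(g_n)\le d_n$ and $d_n/H(g_n)\to0$. Since $H$ is bounded, $d_n\to0$. We shall prove that $H(g_n)\le Cd_n$ along a subsequence. From now on the constants may depend on the sequence, but not on $n$.

\emph{Step 1: the limit.} Along a subsequence, $Q_n\rightharpoonup Q_*$ weakly-$*$ in $L^\infty(0,\infty)$. We claim that $Q_*\not\equiv0$.

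Otherwise $Q_n\to0$ in $L^1_{\rm loc}$. The bounds on mass, energy and exponential moment give a fixed interval $[r,r']\subset(0,\infty)$ with $g_n([r,r'])\ge c$. Its part where $Q_n<1/2$ has mass at most $2\int_r^{r'}Q_n\sqrt x\,dx\to0$. In (\ref{two}), take $x_1,x_2$ in the remaining part, and take $x_3\in[r/2,r]$ with $u_3\ge2$. This gives $D(g_n)\ge c$, a contradiction.

Since $\Psi(a,b)\ge(a-b)^2$ on $[0,1]^2$, we have
\begin{equation}\label{lim}
Q_n(x_1)Q_n(x_2)-Q_n(x_3)Q_n(x_4)\to0\quad\text{in }L^2_{\rm loc}(Z\cap(0,\infty)^4).
\end{equation}
Each product involves two independent variables, so it converges weakly to the corresponding product for $Q_*$. Averaging the limiting identity in $x_3$ gives $Q_*(x)Q_*(y)=G(x+y)$ almost everywhere, where $G(z)=z^{-1}(Q_**Q_*)(z)$ is continuous. Integration in $y$ against a smooth test function shows that $Q_*$ is smooth. Then $Q_*'(x)Q_*(y)=Q_*(x)Q_*'(y)$, so $Q_*=e^{-\alpha-\beta x}$. Here $\beta>0$ because the mass is bounded, and $\alpha\ge0$ because $Q_*\le1$.

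Now integrate (\ref{lim}) over $x_2\in[2,3]$ and $x_3\in[1,2]$. The integral of the second product converges boundedly for each $x_1$, and $\int_2^3Q_n$ has a positive limit. Hence $Q_n\to Q_*$ locally in measure.

A dilation of the energy variable multiplies $D$ and $H$ by fixed constants, so we may assume $\beta=1$. We fix $L\ge\max\{6,64\alpha\}$ so large that the number $\epsilon(L)$ in Step 4, which does not depend on $n$, is at most $1/2$. We take $n$ large and omit it from the notation.

\emph{Step 2: a chain of affine functions.} Put
\[
R_j=2^{-j}L,\qquad e_j^2=R_j^{-3/2}D_{R_j}.
\]
The regions defining the $D_{R_j}$ have bounded overlap, so $\sum_jD_{R_j}\le Cd$. Let $A$ be a large constant. We construct $R_j$-admissible functions $\ell_j=a_j+b_jx$ such that
\begin{equation}\label{chain}
e_{R_j}(\ell_j)\le Ce_j\le\varepsilon_0,\qquad|b_{j+1}-b_j|+R_j^{-1}|a_{j+1}-a_j|\le Ce_j,
\end{equation}
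with $C$ independent of $A$. We stop at the first index $J$ for which
\[
R_J^{3/2}\le Ad\qquad\text{or}\qquad|a_J|>R_J/16 .
\]

Lemma \ref{fit}, applied to $\alpha+x$, provides $\ell_0$, with $(a_0,b_0)\to(\alpha,1)$ as $n\to\infty$. In particular $J\ge1$.

Suppose that the construction has reached $j$ without stopping. Then $\sum_{i\le j+1}e_i\le CA^{-1/2}$. For large $A$ this gives $|b_j-1|\le1/8$. Since $|a_j|\le R_j/16$, the function $\ell_j$ is $R_{j+1}$-admissible, and $\ell_j\ge R_j/4$ on $[R_j/2,R_j]$. By Lemma \ref{ext}, $e_{R_{j+1}}(\ell_j)\le Ce_j$. Lemma \ref{fit} then provides $\ell_{j+1}$ satisfying (\ref{chain}). It is $R_{j+1}$-admissible if $A$ is large.

The construction stops because $d>0$. We now fix $A$. By (\ref{cH}),
\begin{equation}\label{Hj}
\cH_{R_j}(\ell_j)\le CD_{R_j},\qquad0\le j\le J .
\end{equation}

\emph{Step 3: energies below $L$.} We distinguish two cases.
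\begin{itemize}
\item Case I: $a_J>R_J/16$. We put $\ell=a_J+b_0x$.
\item Case II: $a_J\le R_J/16$. We put $\ell=b_0x$.
\end{itemize}
In Case II,
\begin{equation}\label{II}
R_J^{3/2}\le Cd .
\end{equation}
Indeed, either this is the stopping condition, or $a_J<-R_J/16$. In the latter event $\ell_J\le-R_J/32$ on $[0,R_J/64]$, while $u\ge0$. Then (\ref{II}) follows from (\ref{cons}) and (\ref{Hj}).

By (\ref{chain}), $|a_J-a_0|\le C\sqrt d$. So in both cases the coefficients of $\ell$ tend to $(\alpha,1)$.

Let $Y_j=[R_j/2,R_j]$ for $j<J$, and $Y_J=[0,R_J]$. Consider any $j<J$, or $j=J$ in Case I. On $Y_j$ both $\ell$ and $\ell_j$ lie between $R_j/16$ and $2R_j$. The inequality $k(Q,q)\le(Q-q)^2/(q(1-q))$ gives
\[
k(Q,e^{-\ell})\le CR_j^{-1}\min\{|u-\ell|,1\}^2\qquad\text{on }Y_j .
\]
Let $\sigma_j=R_j^{-1}\sup_{Y_j}|\ell-\ell_j|\le2$. By (\ref{cons}) and (\ref{Hj}),
\[
\int_{Y_j}k(Q,e^{-\ell})\,dm\le C\big(D_{R_j}+R_j^{3/2}\sigma_j^2\big).
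\]
We compare $b_j$ with $b_0$, and $a_j$ with $a_J$, by means of (\ref{chain}). This gives
\[
R_j^{3/4}\sigma_j\le C\sum_{i<j}2^{-3(j-i)/4}\sqrt{D_{R_i}}+C\sum_{j\le i<J}2^{-(i-j)/4}\sqrt{D_{R_i}}+C\,2^{-(J-j)/4}\sqrt d .
\]
The last term is needed only in Case II, where it comes from $|a_J|\le R_J/4$ and (\ref{II}). Young's inequality for sequences yields $\sum_jR_j^{3/2}\sigma_j^2\le Cd$.

It remains to treat $Y_J$ in Case II. Write $R=R_J$. By (\ref{en}), (\ref{II}), and (\ref{cons}) on $Y_{J-1}$, we have $\int_{Y_J}\ell\,dg\le Cd$. Since $s(f)\ge P(u)$, on $Y_J$ we have
\[
P(\ell)-s(f)\le\log\frac{1-e^{-u}}{1-e^{-\ell}}\le C+\log\frac Rx+\frac{\min\{u,1\}}R .
\]
The last term is at most $4$ where $u\le4R$. Elsewhere $|u-\ell_J|\ge u/2$, and that term is at most $4R^{-1}(1+f)\min\{|u-\ell_J|,1\}^2$. So (\ref{rel}) gives
\[
\int_{Y_J}k(Q,e^{-\ell})\,dm\le C\big(d+R^{3/2}+\cH_R(\ell_J)\big)\le Cd .
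\]
We have proved, in both cases,
\begin{equation}\label{low}
\int_{[0,L]}k(Q,e^{-\ell})\,dm\le Cd .
\end{equation}

\emph{Step 4: energies above $L$.} In this step the constants $C_*$ do not depend on $L$, provided that $n$ is large. Let
\[
q=Qe^\ell,\qquad\Xi(q)=q\log q-q+1,\qquad U=e^{-\ell}(\sqrt q-1)^2 .
\]
We have $k(Q,e^{-\ell})=e^{-\ell}\Xi(q)+(1-e^{-\ell})\Xi\big(\frac{1-Q}{1-e^{-\ell}}\big)$ and $(\sqrt q-1)^2\le\Xi(q)\le(q-1)^2$. It follows that $U\le k(Q,e^{-\ell})$ everywhere, and that $k(Q,e^{-\ell})\le C_*e^{-\ell}\Xi(q)$ for $x>L$.

Let $\gamma_0>0$ be a quarter of the exponent in the moment hypothesis. For $x\ge1$, $0\le q\le e^{\ell(x)}$ and $b\ge0$, we claim that
\begin{equation}\label{pt}
\Xi(q)\le C_*\big[\sqrt x\,\Psi(q,b)+xe^{\gamma_0\sqrt x}(\sqrt b-1)^2\big].
\end{equation}
If $q\le4$, use $\Xi(q)\le9(\sqrt q-1)^2$ and $\Psi(q,b)\ge4(\sqrt q-\sqrt b)^2$. If $q>4$ and $b\le2$, use $\Psi(q,b)\ge\frac q2\log\frac q2$. If $q>4$ and $b>2$, then $\Xi(q)\le C_*xq$. In this last case either $q\le be^{\gamma_0\sqrt x}$, or $\Psi(q,b)\ge(1-e^{-\gamma_0})\gamma_0\,q\sqrt x$. This proves (\ref{pt}).

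By Step 1, the set $Y=\{x\in[1,2]\setminus\cS:\frac12\le q\le2\}$ has measure at least $1/2$. Take
\[
x=x_1>L,\qquad x_2\in Y,\qquad x_3\in[x/3,2x/3],\qquad b=q_3q_4/q_2 .
\]
Then $x_4\in[x/3,x]$, $\Phi\ge1$, and $\Psi(Q_1Q_2,Q_3Q_4)=Q_2e^{-\ell(x)}\Psi(q_1,b)$. Moreover
\[
\sqrt{q_2}\,(\sqrt b-1)=\sqrt{q_4}\,(\sqrt{q_3}-1)+(\sqrt{q_4}-1)+(1-\sqrt{q_2}),
\]
and hence
\[
e^{-\ell(x)}(\sqrt b-1)^2\le C_*\big(Q_4U_3+e^{-\ell(x_3)}U_4+e^{-\ell(x)}U_2\big).
\]
Average (\ref{pt}) over $x_2,x_3$, multiply by $e^{-\ell(x)}$, and integrate in $dm(x)$. By (\ref{Th1}) we obtain
\begin{multline*}
\int_{x>L}k(Q,e^{-\ell})\,dm\le C_*d\\
+C_*\iiint e^{\gamma_0\sqrt x}\big(Q_4U_3+e^{-\ell(x_3)}U_4+e^{-\ell(x)}U_2\big)dx_2dx_3dm(x).
\end{multline*}

We split $dm=dg+\sqrt x\,dx$. In the $dg$ part we bound $Q_4$ and $e^{-\ell(x_3)}$ by $1$, and $xe^{-\ell(x)}$ by $C_*$. In the Lebesgue part we take $(x_2,x_3,x_4)$ as variables for the first two terms, and use $x\le3\min\{x_3,x_4\}$ and $Q\le f$. The triple integral, with its constant, is then at most
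\[
C_*\int_{x\ge L/3}e^{2\gamma_0\sqrt x}\big(dg+x^2e^{-x/2}dx\big)\int_1^\infty U\,dx\le\epsilon(L)\,H(g|\ell).
\]
By the moment hypothesis, $\epsilon(L)$ can be taken independent of $n$ and tending to zero as $L\to\infty$.

Together with (\ref{low}), this gives $H(g|\ell)\le Cd+\frac12H(g|\ell)$. Since $H(g|\ell)$ is finite, (\ref{dual}) yields $H(g)\le Cd$. This is the desired contradiction.
\end{proof}

\section{End of the proof of Theorems \ref{T4} and \ref{T1}.}

\begin{proof}[Proof of Theorem \ref{T4}]
By Propositions \ref{mom}, \ref{Hthm} and \ref{EEP}, $H(g_t)$ is nonincreasing for $t\ge2$, and $(1+c)H(g_{t+1})\le H(g_t)$ there. Hence
\[
H(g_t)\le Ce^{-ct}.
\]
It suffices to consider large $t$.

Let $q=e^{-\ell_\infty}$. On $(0,\infty)$ we have $d|g-g_\infty|=|Q-q|(1-q)^{-1}dm$, and Pinsker's inequality gives $k(Q,q)\ge2(Q-q)^2$. For $0<R\le1$ we apply the Cauchy--Schwarz inequality on $[R,1/R]$, and use the second moments on $(1/R,\infty)$. This gives, for $s\ge2$,
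\[
\int_{[R,\infty)}(1+x)\,d|g_s-g_\infty|\le C\big(R^{-3}\sqrt{H(g_s)}+R\big).
\]
Take $R=e^{-c't}$ with $c'$ small. The right-hand side is then at most $CR$ for $t-1\le s\le t$.

Let $n_\infty=g_\infty(\{0\})$ and $\rho=\sqrt R$. Since $g_\infty((0,R))\le C\rho$, conservation of mass gives
\begin{equation}\label{near}
|g_s([0,R))-n_\infty|\le C\rho,\qquad n_\rho(s)\ge(1-\rho)^2g_s([0,R))\ge N:=n_\infty-C\rho .
\end{equation}
Put $\theta=\rho^{1/10}$. If $N\ge\theta$, the time in Proposition \ref{crit}, with radius $\rho$, satisfies $\tau\le C\rho^{1/2}\log(1/\rho)$. Applying that proposition with $t_0=t-\tau$ gives
\[
g_t(\{0\})\ge n_\infty-C\theta .
\]
If $N<\theta$ this is trivial. With (\ref{near}) it follows that $|g_t-g_\infty|([0,R))\le C\theta$. Since $\theta=e^{-c't/20}$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By (\ref{eq}) and Theorem \ref{T4}, $g_t(\{0\})\ge\delta-Ce^{-ct}$. This proves the first assertion. Applying it to a continuation of a mild solution proves the second.
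\end{proof}

\section{Optimality of the logarithmic bound.}

We perturb an equilibrium close to the critical one, and prove that the perturbation grows at a rate independent of $\delta$. We use the norm
\[
\|h\|=\sup_x\min\{x,1\}|h(x)|+\int(1+x)\sqrt x\,|h|\,dx .
\]
The role of the weight $x$ at the origin was recognized in \cite{Lu14,BV}. Our treatment of the quadratic terms follows \cite{MW}.

\begin{lemma}\label{multi}
If $\|a\|,\|b\|,\|c\|\le1$, then
\[
\|\Gamma_3(a,b,c)\|+\sup_x\Big(\min\{x,1\}|\Gamma_2(a,b)|+|\nu_3(a,b)|+\frac{|\nu_2(a)|}{1+\sqrt x}\Big)\le C .
\]
\end{lemma}

\begin{proof}
Each of the three functions is bounded by $\max\{1,1/x\}$. Its absolute value has integral at most $C\lambda_Y$ on $[Y,2Y]$, where $\lambda_Y=\min\{1,Y^{-3/2}\}$. All sums below are dyadic.

As in Lemma \ref{cont}, both $\min\{x,1\}|\Gamma_3|$ and $\min\{x,1\}|\Gamma_2|$ are at most
\[
C\min\{x^{1/2},x^{-1/2}\}\sum_{Y\le Z}\lambda_Y\lambda_Z\sqrt{\min\{x,Y\}}\,\max\Big\{1,\frac1{\max\{x,Z\}}\Big\}.
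\]
This is bounded for $x\ge1$. For $x\le1$, the ranges $Z\le x$, $x<Z\le1$ and $Z>1$ contribute at most $C$, $C\sum_{Z>x}(x/Z)(1+\log(Z/x))$ and $Cx\log(2/x)$, respectively. These are bounded too.

For the integral part of $\|\Gamma_3\|$ we use $x_2,x_3,x_4$ as variables. This gives the convergent sum
\[
C\sum_{Y_1\le Y_2\le Y_3}\sqrt{Y_1}\,(1+Y_3)\,\lambda_{Y_1}\lambda_{Y_2}\lambda_{Y_3}.
\]

For $\nu_3$ we use (\ref{W}). The region $y\le x$ contributes at most $Cx^{-1/2}\sum_{Y\le Z\le2x}\sqrt Y\le C$. In the region $y>x$, the integral over $z\in[y,y+x]$ is at most $x/y$ if $y\le1$, and at most $1$ if $y>1$. So this region also contributes at most $C$.

The bound for $\nu_2$ follows from (\ref{V}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\beta$ be such that $(e^{\beta x}-1)^{-1}$ has energy $E$. The stationary solution
\[
f^\flat=(e^{\delta^2+\beta x}-1)^{-1}
\]
has mass $M_c(E)-O(\delta)$ and energy $E-O(\delta^2)$. Also $\|(1+x)f^\flat\|\le C$, uniformly in $\delta$. We can therefore choose $c_1,c_2=O(\delta)$ such that
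\[
f_0=f^\flat+c_1\mathbf 1_{[1,2]}+c_2\mathbf 1_{[2,3]}
\]
has mass $M_c(E)+\delta$ and energy $E$. For small $\delta$ it is nonnegative, and it satisfies the hypotheses of Theorem \ref{mild}.

Let $f$ be the mild solution and $h=f-f^\flat$. Then $\|h(t)\|$ is continuous on $[0,\Tm)$ and $\|h(0)\|\le C\delta$. By Proposition \ref{mom}(ii), $M_{3/2}(t)\le C$. From (\ref{gl}) and $\nu_3(f,f)\ge0$ we get
\begin{align*}
\partial_t|h|&\le|\Gamma_2(h,f+f^\flat)|-\nu_2(f)|h|+|\Gamma_3(f,f,f)-\Gamma_3(f^\flat,f^\flat,f^\flat)|\\
&\quad+\big(|\nu_2(h)|+|\nu_3(h,f+f^\flat)|\big)f^\flat .
\end{align*}
Suppose that $\|h\|\le1$. Lemma \ref{multi} bounds the last two terms by $C\|h\|$ in the full norm, and the first term by $C\|h\|$ in the supremum part of the norm.

It remains to integrate the first two terms against $(1+x)\sqrt x$. By the symmetry $x_1\leftrightarrow x_2$, the result is at most
\[
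\iint V(y,z)\,|h(y)|\Big[(f+f^\flat)(z)\Big(1+\frac{y+z}2\Big)-f(z)(1+y)\Big]dydz,
\]
where $V$ is extended symmetrically. The bracket is at most $y|h(z)|+(1+z)(f+f^\flat)(z)$. By (\ref{V}) and the bound on $M_{3/2}$, the integral is at most $C\|h\|$.

Gronwall's lemma now gives $\|h(t)\|\le C\delta e^{Ct}$ as long as $\|h\|\le1$. Hence $\|h(t)\|\le1$ for $t<\min\{\Tm,c\log(1/\delta)\}$, if $\delta$ is small. On this interval $\cT(t)\le C$. By Lemma \ref{cont}, $\Tm\ge c\log(1/\delta)$.
\end{proof}

\end{document}
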